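\documentclass{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\V}{\mathcal V}
\newcommand{\Eu}{\mathsf E}
\newcommand{\qf}[1]{\langle #1\rangle}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\adj}{adj}

\title{Rationality of real conic bundle threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

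\begin{abstract}
We determine which real conic bundle threefolds are rational over $\R$, with no restriction on the base surface or on the discriminant curve. The rational ones fall into five explicit families. Irrationality of the others rests on a real form of the obstruction from quantum cohomology, on intermediate Jacobians, and on a new obstruction coming from Lagrangian spheres without real points. In particular, we prove Shokurov's conjecture over $\R$, show that the threefolds $x^2+y^2+z^2=u\,p(u)$ of Colliot-Th\'el\`ene and Pirutka are irrational, and settle the remaining cases with quartic discriminant curve.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective real variety that is birational to projective space has a nonempty connected real locus. For geometrically rational surfaces the converse is a theorem of Comessatti. In dimension three the converse fails, and conic bundles have been the main testing ground for what should replace it. In this paper we decide the rationality of every real conic bundle threefold. Varieties and maps are defined over $\R$ unless we say otherwise, and ``rational'' means $\R$-rational.

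Over $\C$, the problem was reduced by work of Beauville, Iskovskikh and Shokurov to a conjecture of Shokurov (see \cite{Pr}), which was recently proved by Cavenaghi--Katzarkov--Pomerleano--Zhang \cite{CKPZ}. Over $\R$, Benoist--Wittenberg \cite{BW1,BW2} and Hassett--Tschinkel \cite{HT} found further obstructions in the intermediate Jacobian and its torsors. These were applied by Frei--Ji--Sankar--Viray--Vogt \cite{F1,F2} and by Ji--Ji \cite{JJ} to double covers of $\PP^1\times\PP^2$ with smooth quartic discriminant curve. That work gives a criterion unless the quartic is a single oval. Colliot-Th\'el\`ene and Pirutka \cite{CTP} singled out the threefolds $x^2+y^2+z^2=u\,p(u)$, on which these obstructions vanish. Benoist and Pirutka \cite{BP} proved that $x^2+y^2=f(u,v)$ is irrational when $f$ defines a nodal rational curve of even degree at least $12$, and conjectured that degree at least $6$ suffices.

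To state our result, let $\alpha$ be the Brauer class of the generic conic. Contracting curves on the base that are negative for $2K_S+\Delta$, where $\Delta$ is the ramification curve of $\alpha$, leads to a \textsf{minimal model} $(S,\Delta)$ with at worst $A_1$ singularities (Section~\ref{sec:models}). A component of $\Delta$ is \textsf{split} if the residue of $\alpha$ along it is $-1$.

We call $\alpha$ \textsf{ruled} if it has at most three geometric ramification points on the generic member of some pencil of curves of genus zero. The threefold is then birational to a fibration $X(\Gamma,\beta)\to\PP^1$ whose generic fiber is the Weil restriction, along a double cover $\Gamma\to\PP^1$, of a conic with class $\beta\in\Br\R(\Gamma)$ (Section~\ref{sec:ruled}). For a quadratic form $\varphi$ of odd dimension, $c(\varphi)$ denotes the Brauer class of its even Clifford algebra.

\begin{thm}\label{thm:main}
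Let $X$ be a smooth projective real threefold birational to a conic bundle over a geometrically rational surface, with $X(\R)$ nonempty and connected. Let $(S,\Delta)$ be any minimal model. Then $X$ is rational if and only if one of the following holds. In \eqref{it:4}--\eqref{it:cone}, $\Delta$ has no split component and is the discriminant of the indicated form.
\begin{enumerate}
\item\label{it:ruled} The class $\alpha$ is ruled, and one of the following holds:
\begin{enumerate}
\item $\beta=0$;
\item $\Gamma=\PP^1\sqcup\PP^1$, and $\beta$ ramifies over at most three points of $\PP^1$;
\item $\Gamma$ is a smooth conic, and $\beta$ ramifies at no more than two points;
\item $\Gamma$ has genus one, and $\beta$ is unramified and nonconstant.
\end{enumerate}
\item\label{it:4} $S=\PP^2_u$, and for a form $M(t,u)$ of bidegree $(2,2)$ on $\PP^1\times\PP^2$ one of the following holds:
\begin{enumerate}
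\item $\alpha=c(M(\cdot,u)\perp\qf{-1})$, and no $M(t,\cdot)$ is negative definite;
\item $\alpha=c(M(\cdot,u)\perp\qf{1,1,1})$, and no $M(t,\cdot)$ has two positive eigenvalues.
\end{enumerate}
\item\label{it:5} $S=\PP^2$, and $\alpha=c(N)$ for a symmetric $5\times5$ matrix $N$ of linear forms.
\item\label{it:sphere} $S$ is the sphere, with real points $[v]\in\PP^1(\C)$, and $\alpha=c(N_v\perp\qf{-1,-1})$. Here $N_v(x)=v^*H(x)v$ for a Hermitian $2\times2$ matrix $H$ of ternary quadratic forms, and no $H(x)$ with $x$ real is negative definite.
\item\label{it:cone} $S$ is the cone $\PP(1,1,2)_{[t_0:t_1:y]}$, and $\alpha=c((yA_0-A_1)\perp\qf{-1,-1})$. Here $A_0(x)$ is a nondegenerate ternary form, $A_1(t,x)$ has bidegree $(2,2)$, and $A_1(\cdot,x)$ is not positive definite at any real zero $x$ of $A_0$.
\end{enumerate}
\end{thm}

The hypotheses on the base and on $X(\R)$ are necessary for rationality, so the theorem covers all real conic bundle threefolds. It can be applied in practice: the pencil in \eqref{it:ruled} is read off from the minimal model, and the forms in \eqref{it:4}--\eqref{it:cone} come from a free resolution attached to the discriminant cover.

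\begin{cor}\label{cor:main}
\leavevmode
\begin{enumerate}
\item A standard real conic bundle $X\to S$ with $|2K_S+\Delta|\ne\emptyset$ is irrational. In particular, $x^2+y^2=f(u,v)$ is irrational whenever $f$ defines a geometrically irreducible nodal curve in $\PP^2$ of even degree at least $6$.
\item The threefold $x^2+y^2+z^2=u\,p(u)$ is irrational for every nonconstant positive separable polynomial $p$.
\item A smooth double cover of $\PP^1\times\PP^2$ branched in bidegree $(2,2)$ is rational if and only if its projection to $\PP^1$ has a section.
\item There are two rational conic bundles over $\PP^2$ with the same discriminant cover and nonisomorphic generic fibers.
\end{enumerate}
\end{cor}

Part (1) proves the conjecture of Benoist and Pirutka over $\R$. It does not follow from the complex case, since these threefolds are $\C$-rational. Part (3) includes the one oval case left open in \cite{JJ,F2}, and part (4) answers a question raised in \cite[Section 1]{F2}.

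Two of our irrationality criteria use the atoms of Katzarkov--Kontsevich--Pantev--Yu \cite{KKPY}, and hence Iritani's blow-up theorem \cite{I1}. One adapts the strategy of \cite{CKPZ} to the real and singular setting. The other is a numerical inequality specific to real structures. Neither applies to parts (2) and (3) of the corollary, for which we need a new obstruction. Let $\sigma$ be complex conjugation on $X(\C)$, and fix a K\"ahler form with $\sigma^*\omega=-\omega$. An \textsf{antipodal sphere} is a $\sigma$-invariant Lagrangian $3$-sphere on which $\sigma$ acts as the antipodal map.

\begin{thm}\label{thm:sphere}
If a smooth projective real threefold $X$ contains an antipodal sphere that is nonzero in $H_3(X(\C),\F_2)$, then $X$ is irrational.
\end{thm}

\subsection{Outline}
Section~\ref{sec:prelim} constructs minimal models and normal forms for $\alpha$, and recalls what we need about intermediate Jacobians. Section~\ref{sec:GW} proves the three obstructions that come from Gromov--Witten theory. Section~\ref{sec:families} treats the five remaining families and proves Theorem~\ref{thm:main}.

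\section{Preliminaries}\label{sec:prelim}

We discuss quadratic forms in Section~\ref{sec:forms}, minimal models in Section~\ref{sec:models}, determinantal equations in Section~\ref{sec:det}, and intermediate Jacobians in Section~\ref{sec:IJ}. All base surfaces are geometrically rational. Real loci and their subsets are given cohomology with $\F_2$ coefficients.

\subsection{Quadratic forms and conic bundles}\label{sec:forms}

The class $c(\varphi)$ is unchanged by scaling and by Witt equivalence. For a ternary form it is the class of the conic. A real form of dimension five has $c=0$ exactly when its signature is $(3,2)$ or $(2,3)$. For $\varphi$ ternary and $\psi$ binary,
\begin{equation}\label{eq:cliff}
\begin{aligned}
c(\varphi\perp\qf{-1,-1})&=c(\varphi)+(-1,-\det\varphi),\\
c(\psi\perp\qf{1,1,1})&=c(\psi\perp\qf{-1})+(-1,-1).
\end{aligned}
\end{equation}

\begin{thm}\label{thm:classical}
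\leavevmode
\begin{enumerate}
\item \textup{(Witt \cite{Wi})} Over the function field of a real curve, every nonnegative function is a sum of two squares. Every Brauer class has the form $(-1,b)$ and is determined by its values at real points. A form of dimension at least three that is indefinite at almost all real points is isotropic.
\item \textup{(Amer \cite{Am})} Two forms $\varphi_0,\varphi_1$ over a field $k$ of characteristic zero vanish on a common $r$-dimensional subspace if and only if $t\varphi_0+\varphi_1$ vanishes on an $r$-dimensional subspace over $k(t)$.
\item \textup{(Elman--Lam \cite{EL})} Over the function field of a real surface, forms are classified by dimension, discriminant, Clifford invariant and signatures.
\end{enumerate}
\end{thm}

Let $\varphi$ be a family of forms of odd dimension over a smooth surface, whose determinant defines a nodal curve. The residue of $c(\varphi)$ along this curve is, up to sign, a nonzero diagonal entry of $\adj\varphi$. The corank is one at smooth points. At a node it is one or two. In the first case the residue is unramified on both branches. In the second case the linear part of $\varphi$ on the kernel is $\qf{u,v}$ in suitable complex coordinates, and the residue ramifies on both branches. If the second case occurs at every node, the total space $\{\varphi=0\}$ is smooth. We will use this last fact often.

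\begin{defn}
A smooth projective model $T$ of the base is \textsf{good} if the ramification curve $\Delta_T$ of $\alpha$ is nodal and the residue ramifies on both branches at every node.
\end{defn}

\begin{lem}\label{lem:good}
Good models exist. Over a good model $T$, the class $\alpha$ is represented by a flat conic bundle $\pi\colon X_T\to T$ with smooth total space and discriminant $\Delta_T$. Moreover:
\begin{enumerate}
\item $\Omega:=\pi(X_T(\R))$ is the closure of the set of real points where $\alpha$ is defined and vanishes. It contains $\Delta_T(\R)$, and it is connected if and only if $X_T(\R)$ is.
\item A split component $C$ is smooth, geometrically irreducible and disjoint from the other components, and $C^2$ is even.
\end{enumerate}
\end{lem}

\begin{proof}
Start with a smooth model on which the ramification curve is nodal. At each point of codimension one, a multiple of the ternary form has a lattice whose discriminant has valuation one if $\alpha$ ramifies and zero otherwise. Reflexive sheaves on a smooth surface are locally free, so these lattices give a conic bundle whose discriminant is the ramification curve. Now blow up the nodes of corank one. The exceptional curves are unramified, so the new model is good. Repeating the construction on any good model gives $X_T$.

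Part (1) holds because $X_T(\R)$ is a compact manifold, singular conics have real points, and the real locus of a conic is connected or empty. A split component is geometrically irreducible because $-1$ is not a square on it, and it contains no node because its residue is unramified. Its preimage is a pair of conjugate ruled surfaces $D_1,D_2$ meeting along a section $e$. Hence $C^2=(D_1+D_2)\cdot e=2D_1\cdot e$.
\end{proof}

\begin{lem}\label{lem:semidef}
Assume $X(\R)\ne\emptyset$. Suppose that $\alpha=c(\varphi)$, where $\varphi$ is a family of five-dimensional forms with discriminant $\Delta_T$ over a dense open subset of $T$ with connected real locus. Let $\lambda_1\ge\dots\ge\lambda_5$ be its eigenvalues. On that real locus, $\Omega=\{\lambda_2\ge0\ge\lambda_4\}$, and $\varphi$ is nowhere semidefinite.
\end{lem}

\begin{proof}
The description of $\Omega$ follows from Lemma~\ref{lem:good}(1). Since $\Delta_T(\R)\subset\Omega$, there is no semidefinite member of corank one. A region of definite members would have such a member on its boundary, so there is no definite member.

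At a semidefinite member of corank two, the linear part on the kernel is a pencil of binary forms with nondegenerate discriminant. If the pencil contains a definite form, it contains definite forms of both signs, and $\varphi$ is definite somewhere nearby. Otherwise all nearby members have signature $(4,1)$ or $(1,4)$, and the node is not in $\Omega$. Both are impossible.
\end{proof}

\subsection{Minimal models}\label{sec:models}

A \textsf{model} $(S,\Delta)$ is obtained from a good model $T$ by contracting some split components $\Theta_1,\dots,\Theta_n$ that are geometrically $(-2)$-curves. The curve $\Delta$ is the image of the rest of $\Delta_T$, and it lies in the smooth locus. A model is \textsf{minimal} if it has no birational extremal contraction that is negative for $K_S+\frac12\Delta$. Over $\C$ this is the minimal model program for orders \cite{CI}. The singular points are forced on us by the split components.

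\begin{prop}\label{prop:MMP}
Such a contraction takes a model to a model, so minimal models exist. If $X(\R)\neq\emptyset$, every minimal model satisfies one of the following:
\begin{enumerate}[label=\textup{(\Alph*)}]
\item $2K_S+\Delta$ is nef;
\item $\rho(S)=1$, and either $K_S^2\le5$ or $\Delta$ is a split curve of positive genus;
\item $\alpha$ is ruled;
\item $\Delta$ has no split component, and it is a plane quartic, a plane quintic, or a cubic section of the sphere or of the quadric cone.
\end{enumerate}
\end{prop}

\begin{proof}
Let $C$ be the contracted curve and $C_1$ a geometric component. Then $C^2<0$, $C_1^2<0$ and $(2K_S+\Delta)\cdot C_1<0$.

If $C$ is a split component of genus $g$, then $4g-4<C^2<0$. Since $C^2$ is even, $C$ is a $(-2)$-curve.

If $C$ is a nonsplit component, then $(K_S+\Delta)\cdot C_1=2g-2+b$, where $g$ is the geometric genus of $C_1$ and $b$ is the number of branch points of its double cover. The cover is connected, so this number is nonnegative. Hence $C_1$ is a $(-1)$-curve and $b=2$. It equals its conjugate or is disjoint from it, and it contracts to a node of the required kind.

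If $C\not\subset\Delta$, the strict transform of $C_1$ on $T$ is a $(-1)$-curve, and $\Delta\cdot C_1\le1$. If it meets no $\Theta_i$, the contraction clearly gives a model. Otherwise $C_1^2<0$ forces it to meet exactly one $\Theta_i$, once, and then $C^2<0$ forces $C_1$ to be real. Contracting it and then $\Theta_i$ gives a smooth point lying on at most one smooth branch of $\Delta$.

Now let $(S,\Delta)$ be minimal, with $2K_S+\Delta$ not nef. If there is an extremal contraction to a curve, then $\alpha$ is ruled. Otherwise $\rho(S)=1$ and $-(2K_S+\Delta)$ is ample. Put $d=K_S^2$. Every invariant class $v\in\Pic T_\C$ satisfies
\[v^2=(K_T\cdot v)^2/d-\textstyle\sum(v\cdot\Theta_i)^2/2,\]
so $d$ divides $2(K_T\cdot v)^2$. There are three classes with $v^2=0$ and $K_T\cdot v=-2$ when $d=6$, and one is invariant. There are two when $d=7$, and their sum is invariant. Thus $d\ne6,7$.

If $d\ge8$, then $S$ is the plane, the sphere or the cone, and $\Delta\in|\OO(e)|$, with $e\le5$ on the plane and $e\le3$ on the quadrics. The class $\alpha$ is ruled in the following cases:
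\begin{itemize}
\item on the plane with $e\le3$, using the lines through a general point;
\item on the cone with $e\le2$, using the rulings;
\item on the sphere with $e\le2$, using the plane sections through two conjugate points, taken to be general points of $\Delta$ if $e=2$. The two exceptional curves are unramified, since $\mathbb A^1_\C$ is simply connected.
\end{itemize}
In the remaining cases $\Delta$ is connected. By Lemma~\ref{lem:good}(2) we are in case (B) or (D).
\end{proof}

\subsection{Determinantal equations}\label{sec:det}

\begin{lem}\label{lem:normal}
In case \textup{(D)} the class $\alpha$ has the following description, where each form has discriminant $\Delta$.
\begin{enumerate}
\item For a quartic, $\alpha$ is one of the two classes in Theorem~\ref{thm:main}\eqref{it:4}, for some form $M$ of bidegree $(2,2)$.
\item For a quintic, either $X_\C$ is birational to a smooth cubic threefold, or $\alpha=c(N)$ for a symmetric $5\times5$ matrix of linear forms.
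\item On the sphere, there is a form $N_v(x)=v^*H(x)v$ such that either $\alpha-c(N)\in\Br\R$ or $\alpha=c(N\perp\qf{-1,-1})$.
\item On the cone, $\alpha=c((yA_0-A_1)\perp\qf{-1,-1})$. Here $A_0$ and $A_1$ are forms with values in $\OO(-4)$ and $\OO(-2)$ on a bundle $\mathcal E$ over $\PP^1$, and $A_0$ is unimodular. The bundle is $\OO(-2)^3$ or $\OO(-1)\oplus\OO(-2)\oplus\OO(-3)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\tilde\Delta$ be the smooth curve defined by the residue, and let $\eta$ be the anti-invariant part of the direct image of $\OO_{\tilde\Delta}$ on $\Delta$. The cover is branched exactly over the nodes, so multiplication gives a symmetric isomorphism $\eta\cong\mathcal Hom(\eta,\OO_\Delta)$. There is no split component, so $H^0(\eta)=0$.

In each case we find a symmetric matrix with cokernel $\eta$ that induces this duality. The diagonal entries of its adjugate give the residue of $\alpha$ up to one global sign. Since $\Br T=\Br\R$, the residues determine $\alpha$ up to a constant class.

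For a plane curve of degree $e$, the minimal resolution of $\eta$ can be chosen symmetric \cite[Theorem B]{B2}:
\[0\to\textstyle\bigoplus\OO(d_i-e)\to\bigoplus\OO(-d_i)\to\eta\to0 .\]
Here $\sum(e-2d_i)=e$, and entries of degree at most zero vanish. Since $H^0(\eta)=H^1(\eta(e-3))=0$, we have $1\le d_i\le e-2$. As the determinant is reduced, $(d_i)$ is $(1,1)$ or $(1,1,2)$ for $e=4$, and $(2,2,2,2,2)$, $(1,2,2)$ or $(1,1,3)$ for $e=5$. The types $(1,1,2)$ and $(1,1,3)$ have a zero diagonal entry. They define conics with a point, so the residue would be geometrically trivial. They are therefore excluded.

For the quartic, adjust the sign of the $2\times2$ matrix and apply \eqref{eq:cliff}. This proves (1).

The type $(1,2,2)$ is the projection of a cubic threefold from a line. The cubic is smooth off the line because the conic bundle is smooth. It is smooth along the line because a singular point there would give a section.

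For a $5\times5$ linear matrix $N$, the residue of $\alpha-c(N)$ along $\Delta$ is a constant sign. A Brauer class on a real line ramifies at an even number of real points, so the sign is $+1$. Moving from $u$ to $-u$ along a general line, the signature of $N$ changes between $(3,2)$ and $(2,3)$ at some point of $\Delta(\R)\subset\Omega$. Both $\alpha$ and $c(N)$ vanish at some nearby point, so $\alpha=c(N)$. This proves (2).

On the sphere we have $S_\C=\PP^1\times\PP^1$ and $\chi(\eta(1,0))=0$. Suppose $s\in H^0(\eta(1,0))$ is nonzero. Then $s^2$, $\bar s^2$ and $s\bar s$ extend to forms $a$, $\bar a$ and $b$ of bidegrees $(2,0)$, $(0,2)$ and $(1,1)$. The equation $a\bar a=b^2$ holds on $\Delta$, hence identically. So $a$ is a square, and the cover is geometrically trivial on a component where $s\ne0$. This is a contradiction.

Thus $\eta(1,0)$ and $\eta(0,1)$ are acyclic, and Beilinson's spectral sequence gives a canonical resolution
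\[0\to\OO(-1,-1)^3\to\OO^3\to\eta(1,1)\to0 .\]
By the duality it is given by a real symmetric matrix $N$, which we write as $v^*Hv$. The class $\alpha-c(N)$ is constant or equal to $(-1,\pm\det N)$. Adjusting the sign of $N$ and using \eqref{eq:cliff} gives (3).

On the cone, let $\mathcal E$ be the direct image of $\eta$ under the triple cover $\Delta\to\PP^1$. Relative duality gives a unimodular form $A_0$ on $\mathcal E$ with values in $\OO(-4)$. Together with $H^0(\mathcal E)=0$, this leaves the two stated splitting types. Put $A_1=A_0(y\,\cdot,\cdot)$ and $N=yA_0-A_1$, which presents $\eta$. The class $\alpha-c(N)$ has residue $-1$ along the $(-2)$-curve. Restricting to a real ruling shows that its constant residue along $\Delta$ is also $-1$. So it equals $(-1,\pm\det N)$, and we conclude as before.
\end{proof}

\subsection{Intermediate Jacobians}\label{sec:IJ}

Write $J(X)$ for the intermediate Jacobian, a real principally polarized abelian variety. Let $j(X)$ be the number of indecomposable factors of $J(X)_\C$ that are stable under conjugation.

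The variety $J(X_T)$ is canonically the Prym variety of $\tilde\Delta\to\Delta_T$; see \cite{B1}, \cite[Section 7]{Pr} and \cite[Section 3]{BW1}. Multiplying the residue by $-1$ therefore replaces $J(X_T)$ by its quadratic twist. A split component $C$ contributes the quadratic twist of $J(C)$ as a factor.

\begin{thm}[{\cite{BW1}, \cite[Theorem 3.11]{BW2}}]\label{thm:BW}
If $X$ is rational, then $J(X)$ is the Jacobian of a real curve. Suppose in addition that $J(X)\cong J(\Gamma)$, where $\Gamma$ is geometrically connected of genus at least two and $\Gamma(\R)\ne\emptyset$. Then every conjugation-invariant algebraic equivalence class of $1$-cycles on $X_\C$ contains a conjugation-invariant rational equivalence class.
\end{thm}

The second statement holds because the corresponding torsor is some $\Pic^i_\Gamma$. By the Torelli theorem, the quadratic twist of the Jacobian of a smooth plane quartic is not a Jacobian.

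\begin{lem}\label{lem:betti}
Suppose that $X$ is rational and $J(X)\cong J(\Gamma)$, where $\Gamma$ is a smooth plane quartic with $s$ ovals. Then $b_1(X(\R))\ge s-1$.
\end{lem}

\begin{proof}
Choose a birational morphism $W\to X$ from an iterated blow-up of $\PP^3$ along smooth centers. The indecomposable factor $J(X)$ of $J(W)$ is the Jacobian of one real center, which is isomorphic to $\Gamma$ by the Torelli theorem. Its exceptional divisor gives real correspondences
\[\Pic\Gamma\to\operatorname{CH}_1(X)\to\Pic\Gamma\]
whose composite is $-1$ in degree zero. Apply the real cycle class maps. The identity of $\tilde H_0(\Gamma(\R))$ then factors through a subspace of $H_1(X(\R))$.
\end{proof}

\section{Obstructions from Gromov--Witten theory}\label{sec:GW}

In this section we prove irrationality in cases (A) and (B) of Proposition~\ref{prop:MMP}, and then prove Theorem~\ref{thm:sphere}. All Gromov--Witten invariants have genus zero.

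\subsection{Real atoms and a numerical inequality}

For a smooth projective real variety $V$, let $\iota=\sqrt{-1}^{\,\deg}\sigma^*$ act on $H^*(V(\C),\C)$. This operator fixes the classes of real algebraic cycles. It is compatible with cup products, Gysin maps and Gromov--Witten invariants, and it splits the even cohomology into eigenspaces $H^+\oplus H^-$.

Identify two Novikov monomials $Q^d$ when the curve classes have the same pairing with $H^+\cap H^2$. Let $\tau=\sum t_a\gamma_a$ be a formal parameter in the part of $H^+$ outside degree two. Big quantum multiplication by the Euler class
\[\Eu=c_1(V)+\textstyle\sum(1-\frac12\deg\gamma_a)\,t_a\gamma_a\]
preserves $H^+$, $H^-$ and $H^{\rm odd}$. Its generalized eigenspaces, over an algebraic closure of the field of coefficients, are the \textsf{atoms} of $V$. The \textsf{type} of an atom is the triple $(a^+,a^-,a^{\rm odd})$ of the dimensions of its three parts.

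\begin{thm}[{\cite[Theorem 1.1]{I1}, \cite[Section 5]{KKPY}}]\label{thm:blowup}
Let $Z\subset V$ be a smooth real center of codimension $r$. The types of the atoms of the blow-up are those of $V$ together with $r-1$ copies of those of $Z$.
\end{thm}

This is the blow-up formula for atoms with the symmetry $\iota$. Iritani's decomposition commutes with $\iota$ because it is reconstructed from Gromov--Witten invariants, pullbacks, Gysin maps and Chern classes, exactly as in \cite[Section 3]{I2}.

\begin{cor}\label{cor:atoms}
Every atom of a rational threefold $X$ has $a^-\le a^+\le2$. Exactly $j(X)$ atoms have type $(2,0,2g)$ with $g>0$.
\end{cor}

\begin{proof}
The atoms of $\PP^3$, of a real point and of a conic have type $(1,0,0)$. A geometrically connected curve of genus $g>0$ has one atom, of type $(2,0,2g)$. Pairs of conjugate points or curves give the types $(1,1,0)$ and $(2,2,4g)$. Apply weak factorization over $\R$ \cite{AKMW}. Each blow-up changes $j$ and the number of atoms of the types $(2,0,2g)$, $g>0$, by the same amount.
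\end{proof}

Let $T$ be a good model with $m$ split components, and put
\[\nu(T)=\tr\big(\iota\mid H^{\rm even}(T)\big)-2m=K_T^2+2\rho(T)-8-2m .\]
The last expression is unchanged when the curves $\Theta_i$ are contracted.

\begin{prop}\label{prop:nu}
If $X_T$ is rational, then $\nu(T)\ge2j(X_T)$. In particular, $X$ is irrational in case \textup{(B)}.
\end{prop}

\begin{proof}
Put $h=-K_{X_T/T}$, let $f$ be the class of a fiber, and omit $\pi^*$ from the notation. The cohomology of $X_T$ is the orthogonal sum of three pieces:
\begin{itemize}
\item $H^*(T)\oplus hH^*(T)$;
\item $H^3(X_T)$;
\item the span of $2m$ classes in $H^-$, namely $D_1-D_2$ and $\ell_1-\ell_2$ for each split component, where $\ell_i$ is a ruling of $D_i$.
\end{itemize}
Set $\tau=0$, keep only curves contracted by $\pi$, and write their Novikov monomials as $q^{h\cdot d}$. The resulting product is $H^*(T)$-linear. Lines in singular fibers sweep out $\pi^*\Delta_T$, and one fiber passes through a general point. Hence $h\star h=h^2+q\Delta_T+4q^2$. Since $\pi_*h=2$ and $\pi_*h^2=-\Delta_T$, we obtain, as in \cite[Section 3]{CKPZ},
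\begin{equation}\label{eq:vertical}
(h-2q)\star(h+2q+\tfrac12\Delta_T)\in\C f .
\end{equation}

On the other two pieces, the term of $h\,\star$ that is linear in $q$ is the cylinder correspondence of the family of lines. It acts as $-2$, since $\ell_1\cdot(\ell_1-\ell_2)=-2$ in the surface over a curve transverse to $\Delta_T$; compare \cite{B1}. The classical term raises degrees. The higher terms vanish. Indeed, on $H^3$ and on $D_1-D_2$ they land in $H^1=0$ and $H^0\cap H^-=0$, and on $\ell_1-\ell_2$ they give cycles of dimension at least two supported in a single fiber.

So $\Eu\,\star$ specializes to an operator with eigenvalues $\pm2q$. The generalized eigenspace for $-2q$ consists of a copy of $H^*(T)$, all of $H^3$, and the $2m$ anti-invariant classes. By Hensel's lemma it is the specialization of a sum of atoms. The sum of $a^+-a^-$ over these atoms is $\nu(T)$, so Corollary~\ref{cor:atoms} gives the inequality.

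In case (B), either $\nu<0$, or $\nu\le1$ and $j\ge1$.
\end{proof}

\subsection{The nef case}

\begin{prop}\label{prop:nef}
If $(S,\Delta)$ is a model with $P=K_S+\frac12\Delta$ nef, then $X$ is irrational.
\end{prop}

\begin{proof}
We find an atom of $X=X_T$ with $a^+\ge\dim H^+(S)\ge3$. Let $g\colon X\to S$ be the projection. The preimage of $\Theta_i$ is $D_1\cup D_2$, and $e_i=D_1\cap D_2$ satisfies $D_1\cdot e_i=D_2\cdot e_i=-1$. Thus $D_1\cong D_2\cong\F_1$, and $e_i$ has normal bundle $\OO(-1)^2$. Write
\[Q^d=q^{h\cdot d}\,\textstyle\prod y_i^{-\Theta_i\cdot d/2}\;Q^{g_*d}.\]
For fixed $g_*d$ the exponents of the $y_i$ are bounded below, because each $-\Theta_i$ is nef over $S$. The exponent of $q$ is fixed by the dimension axiom. The quantum product on $H^+$ is therefore defined over $R=k[[Q^\gamma,t_a]]$. Here $k$ is the fraction field of $\C[q][[y_i^{1/2}]]$, and $\gamma$ runs over effective classes on $S$. Call this algebra $A$, and let $A_0$ be its reduction at $Q^\gamma=t_a=0$.

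\emph{Step 1: $A_0$ has a factor isomorphic to $H^+(S)\otimes k$.}
The algebra $A_0$ contains the ideal $I_0$ spanned by $f$ and the point class. It also contains the ideals $I_i=I_0+\langle\Theta_i,e_i\rangle$ of classes supported over $\Theta_i$. Put $I=I_0+\sum I_i$. Only curves contracted by $\pi$ act on $A_0/I$ and on $I_0$. So these modules are described by \eqref{eq:vertical}, and each $\Theta_i$ acts on them as zero.

On $I_i/I_0$ we have $h\Theta_i=2e_i$. At $y_i=0$ the operator $h\,\star$ thus has eigenvectors $e_i\pm q\Theta_i$, with eigenvalues $\pm2q$.

We compute $\Theta_i\star\Theta_i$ to first order in $y_i$. The curve $e_i$ counts once. The curves $C$ of class $e_i+\ell_1$ form the plane $|\OO_{D_1}(C)|$, with obstruction bundle $H^1(C,N)$ for $N=N_{D_1/X}$. Now $N$ is acyclic and $N(-C)=K_{D_1}$, so the obstruction bundle is $\OO(-1)$. These curves therefore virtually sweep out $-D_1$, and their conjugates sweep out $-D_2$. Hence
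\[\Theta_i\star\Theta_i\equiv4y_i(e_i-q\Theta_i)\pmod{I_0,\ y_i^2}.\]
Since $\Theta_i\,\star$ commutes with $h\,\star$, it acts by $-8qy_i+O(y_i^2)\ne0$ on the eigenline that deforms $e_i-q\Theta_i$.

Let $B_0$ be the factor of $A_0$ on which $h+2q$ and all $\Theta_i$ are nilpotent. It receives no contribution from $I/I_0$, so its dimension is $\dim H^+(S)$. The socle $f$ of $H^+(S)$ is nonzero in $B_0$, so $H^+(S)\otimes k\to B_0$ is an isomorphism. By \eqref{eq:vertical}, the image of $c_1(X)=h-K_S$ in $B_0$ is $-2q-P+bf$ for some $b\in k$.

\emph{Step 2: this factor does not split.}
Lift $B_0$ to a factor $B$ of $A$. For $v\in A$, let $v^\circ$ be the traceless part of its image in $B$, and put $p_l=\tr_B((\Eu^\circ)^l)$ for $l\ge1$. We must show that every $p_l$ vanishes.

Each $v\in A$ defines a derivation $\partial_v$ of $R$: a divisor $D$ multiplies $Q^d$ by $D\cdot d$, and $\gamma_a$ acts as $\partial/\partial t_a$. By flatness of the quantum connection, $\partial_v(\Eu\,\star)$ is the sum of $v\,\star$ and its commutator with the grading operator. Taking traces gives
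\[\partial_vp_l=l\,\tr_B\big(v^\circ(\Eu^\circ)^{l-1}\big).\]
In particular $\partial_\Eu p_l=lp_l$. Moreover $\partial_vp_l=\partial_{v'}p_l$, where $v'$ is the $R$-linear combination of $f$ and of divisors on $S$ that has the same image as $v$ in $B/R\cdot1$.

The fields $\partial_{v'}$ are tangent to the slice $\tau=tf$. By induction on the order of vanishing along this slice, it is enough to prove $p_l=0$ on it.

Curves of a fixed class on $S$ pass through boundedly many general points. So on the slice the structure constants lie in $k[t][[Q^\gamma]]$, and their terms with $\gamma=0$ do not involve $t$. Hence $p_l\in k[t][[Q^\gamma]]$, and $\Eu'=-P+(b-t)f$ up to terms with $\gamma\ne0$. If $F(t)Q^\gamma$ is a nonzero term of $p_l$ of least ample degree, then
\[-(P\cdot\gamma)F+(b-t)\,dF/dt=lF .\]
Comparing leading coefficients gives $l=-P\cdot\gamma-\deg F\le0$, a contradiction. So $\Eu$ has a single eigenvalue on $B$, and Corollary~\ref{cor:atoms} applies.
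\end{proof}

\subsection{Antipodal spheres}

The proof of Theorem~\ref{thm:sphere} compares two real structures that differ by a Dehn twist. This surgery was used for Welschinger invariants of four-manifolds by Brugall\'e--Puignau \cite{BrP}. The neck-stretching argument follows Viterbo and Eliashberg \cite{EGH}. For transversality we refer to \cite{MS}, and to \cite{We} in the real setting.

On a symplectic six-manifold $W$, let $\qf{x,y}_d$ denote the invariant counting spheres of class $d$ through $3$-cycles $x$ and $y$, where $c_1(d)=1$. It is an integer, since $W$ is semipositive.

\begin{lem}\label{lem:parity}
Let $W$ be a closed symplectic six-manifold with an antisymplectic involution $\sigma$ and an antipodal sphere $\Lambda$. Suppose $c_1(d)=1$ and $\sigma_*d=-d$. If $x\in H_3(W,\Z)$ and $x\cdot\Lambda$ is odd, then $\qf{x,\Lambda}_d$ is even.
\end{lem}

\begin{proof}
The sphere has an equivariant Weinstein neighborhood
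\[U=\{(q,p)\in\R^4\times\R^4:|q|=1,\ q\cdot p=0,\ |p|\le\epsilon\},\qquad\sigma(q,p)=(-q,p).\]
Let $\delta$ be the standard Dehn twist, supported in the interior of $U$. Since $\sigma$ reverses the geodesic flow, $\sigma'=\delta\sigma$ is a second antisymplectic involution. By the Picard--Lefschetz formula, $\sigma'_*x=\sigma_*x\pm(x\cdot\Lambda)\Lambda$. It therefore suffices to prove
\begin{equation}\label{eq:parity}
\qf{x,\sigma_*x}_d\equiv\qf{x,\sigma'_*x}_d\pmod2 .
\end{equation}
We use pairs $(J,J')$ of compatible almost complex structures that agree outside $U$ and are anti-invariant under $\sigma$ and $\sigma'$ respectively. A $J$-curve or $J'$-curve is \emph{real} if its image is invariant under the corresponding involution.

\emph{Step 1: for a suitable pair, no real stable curve of class $d$ meets $U$.}
Stretch the neck along $\partial U$, using a generic anti-invariant structure on the completion of $W\setminus U$. Suppose that real curves meet $U$ for arbitrarily long necks. By \cite{BEHWZ} they converge to a building. Its top level has $\sigma$-invariant image. That level has at least one puncture, because the symplectic form is exact on $U$.

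Compute Chern numbers using a trivialization of the canonical bundle on $U$. A $k$-fold closed geodesic of $S^3$ has Morse index $4k-2$. So a simple sphere $C$ in the top level, with punctures of multiplicities $k_1,\dots,k_r$, has Fredholm index
\[2c_1(C)-\textstyle\sum(4k_i-2).\]
This is nonnegative by genericity; when $C$ is real, its real deformation problem has half this index. Hence $c_1(C)\ge\sum k_i$, and the same inequality follows for multiple covers.

The Chern numbers in the top level add up to $1$. So there is exactly one puncture, and its Reeb orbit is $\sigma$-invariant. But Reeb orbits correspond to oriented planes $q\wedge p$, and $\sigma$ reverses the orientation of every such plane. This is a contradiction.

\emph{Step 2: the count modulo $2$.}
The conclusion of Step 1 is an open condition by Gromov compactness, so we may take both $J$ and $J'$ generic. Simple spheres then have $c_1\ge0$. Those with $c_1=0$ form a countable set, and so do those with $c_1=1$ that meet one of them. Thus reducible curves of class $d$ lie in a countable union of real surfaces. Curves of class $d$ sweep out a set of dimension at most four, which meets the fixed locus in dimension at most two.

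Represent $x$ by a generic map from a closed oriented $3$-manifold. It misses all reducible curves, and the finite set $x\cap\sigma x$ misses all curves of class $d$. The triples $(C,y_1,y_2)$ with $y_1\in C\cap x$ and $y_2\in C\cap\sigma x$ therefore form the compact zero set of a Fredholm section of index zero. The degree of this section is $\qf{x,\sigma_*x}_d$.

The section is equivariant for $(C,y_1,y_2)\mapsto(\sigma C,\sigma y_2,\sigma y_1)$, and its restriction to the fixed locus also has index zero. We can make it transverse by an equivariant perturbation: first on the fixed locus, then in the normal direction at the fixed zeros, where the index is again zero, and finally on the free part. The free zeros come in pairs.

So $\qf{x,\sigma_*x}_d$ is congruent modulo $2$ to the degree of the restricted section, whose zeros are the real curves meeting $x$. The same holds for $\sigma'$. By Step 1, the two restricted sections have the same zeros and agree near them. This proves \eqref{eq:parity}.
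\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Suppose $X$ is rational. Choose a sequence of blow-ups $W=W_n\to\dots\to W_0=\PP^3$ along smooth real centers, and a birational morphism $\phi\colon W\to X$.

The morphism $\phi$ is an isomorphism over the complement of a subset of complex dimension at most one. Replace $\Lambda$ by the graph of the differential of a small generic odd function on $\Lambda$. It remains antipodal, and it now avoids this subset. The form $\phi^*\omega+\epsilon\omega_W$ is K\"ahler for any anti-invariant K\"ahler form $\omega_W$. Since $H^2(\Lambda,\R)=0$, Moser's argument moves $\Lambda$ equivariantly to a Lagrangian for this form when $\epsilon$ is small. We obtain an antipodal sphere $\Lambda\subset W(\C)$. It is nonzero modulo $2$, so there is a class $x$ with $x\cdot\Lambda$ odd.

The group $H_3(W,\Z)$ is the orthogonal sum of the groups $H_1(Z,\Z)$, for $Z$ a geometric component of a center. Let $W_i\to W_{i-1}$ be the last blow-up on whose center $\Lambda$ has a nonzero component, say on $Z$. Let $E\to Z$ be the exceptional divisor, and let $d\in H_2(W,\Z)$ be the pullback of the class of its fibers. Then $c_1(d)=1$.

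Every curve of class $d$ maps onto a fiber of $E$. So the virtual class of two-pointed curves pushes forward to a multiple $\mu[E\times_ZE]$ in $W_i\times W_i$. To find $\mu$, restrict to a general very ample surface in $W_{i-1}$. Its preimage in $W$ is an iterated blow-up at points, whose normal bundle is trivial on the curves in question. By deformation to distinct points, the only contracted classes on this surface with $c_1=1$ and nonzero invariant are the total exceptional classes, and each has invariant $1$. Exactly one of these has class $d$ for each point where the surface meets $Z$. Hence $\mu=1$.

It follows that, on classes pulled back from $W_i$, the form $\qf{\cdot,\cdot}_d$ is up to sign the intersection form of their components in $H_1(Z,\Z)$.

On the other hand, $\qf{\cdot,\cdot}_d$ is invariant under the Dehn twist along $\Lambda$. By the Picard--Lefschetz formula there is a number $\lambda$ with
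\[\qf{y,\Lambda}_d=\lambda\,(y\cdot\Lambda)\qquad\text{for all }y\in H_3(W,\Z).\]
Taking $y\in H_1(Z,\Z)$ shows that $\lambda=\pm1$. If $Z\ne\bar Z$, then $\Lambda$ also has a nonzero component on $\bar Z$, and taking $y\in H_1(\bar Z,\Z)$ gives $\lambda=0$. So $Z=\bar Z$ and $\sigma_*d=-d$. Now $\qf{x,\Lambda}_d$ is odd, contradicting Lemma~\ref{lem:parity}.
\end{proof}

\begin{cor}\label{cor:three}
Let $p$ be a separable real binary form of even degree at least four that takes a positive value and has a nonreal root. Then $x^2+y^2+z^2=-p(t)$ is irrational.
\end{cor}

\begin{proof}
As $p$ varies among separable forms, the quadric bundles $x^2+y^2+z^2+p(t)w^2=0$ form a smooth projective family. Choose the coordinate so that $p(0)>0$, and move a pair of conjugate roots to $0$. The limit has a node with local smoothing
\[x^2+y^2+z^2+t^2=-\epsilon,\qquad\epsilon>0 .\]
Symplectic parallel transport along a real path commutes with $\sigma$, and $\sigma$ fixes only the center of the Lefschetz thimble. So the vanishing cycle is an antipodal sphere in the original threefold. It has intersection number $\pm1$ with the sphere lying over an arc that joins one of these two roots to a third root. Now apply Theorem~\ref{thm:sphere}.
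\end{proof}

\section{Rationality in the five families}\label{sec:families}

We now treat cases (C) and (D). Throughout, $X(\R)$ is nonempty and connected. We first explain how the pieces fit together.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In cases (A) and (B) of Proposition~\ref{prop:MMP}, $X$ is irrational by Propositions~\ref{prop:nef} and \ref{prop:nu}. Case (C) is Proposition~\ref{prop:ruled}. In case (D), Lemma~\ref{lem:normal} lists the possible classes. Smooth cubic threefolds are irrational over $\C$ \cite{CG}. The other classes are treated in Propositions~\ref{prop:quartic}, \ref{prop:quintic}, \ref{prop:sphere} and \ref{prop:cone}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
In (1) we may assume that the base is geometrically rational. The base of a standard conic bundle is good. Effectivity of $2K_S+\Delta$ is preserved by contractions, so the minimal model has no negative fibration and is in case (A). For $x^2+y^2=f$ with $\deg f=e$, blowing up the nodes gives a good model on which $2K_T+\Delta_T$ is the pullback of $\OO(e-6)$.

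Part (2) is Corollary~\ref{cor:three}. Part (3) follows from Proposition~\ref{prop:ruled}, since $\Gamma$ has genus two. Part (4) is Example~\ref{ex:two}.
\end{proof}

\subsection{The ruled case}\label{sec:ruled}

Let $\alpha$ be ruled, and put $K=\R(t)$. The generic fiber of $X\dashrightarrow\PP^1$ is a conic bundle surface with at most three singular fibers. By Iskovskikh's classification \cite{Is}, it is $K$-rational if this number is odd, and birational to a form of $\PP^1\times\PP^1$ if it is even. In both cases it is birational to the Weil restriction of a conic over a quadratic \'etale $K$-algebra $L=\R(\Gamma)$. This defines $X(\Gamma,\beta)$, with $\Gamma$ smooth. A general real fiber has real points exactly when $\beta$ vanishes at the real points of $\Gamma$ above it.

By Theorem~\ref{thm:classical}, the conic is $|z|^2=b$, with $z$ ranging over $L(\sqrt{-1})$. We may take $b$ to generate $L$. Substituting $z=(b+\xi)/\zeta$, with $\xi,\zeta$ ranging over $K(\sqrt{-1})$, gives the birational equations
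\begin{equation}\label{eq:weil}
|\xi|^2=\Nm b,\qquad|\zeta|^2=\Tr b+2\operatorname{Re}\xi .
\end{equation}

\begin{prop}[Theorem~\ref{thm:main}\eqref{it:ruled}]\label{prop:ruled}
The threefold $X(\Gamma,\beta)$ is rational if and only if one of the conditions \textup{(a)--(d)} holds.
\end{prop}

\begin{proof}
If $\beta=0$, the generic fiber is rational. Assume $\beta\ne0$. Then $\Gamma$ is either $\PP^1\sqcup\PP^1$ or geometrically connected; put $\varepsilon=0$ or $\varepsilon=1$ accordingly. Let $r$ be the number of ramification points of $\beta$, which are all real.

We view \eqref{eq:weil} as a conic bundle over the surface $|\xi|^2=\Nm b$, and construct a good model $T$ of this surface with
\begin{equation}\label{eq:nu}
\nu(T)=4-2\varepsilon-r .
\end{equation}
The conic bundle is the quotient map for the action of the unit circle on $z$. It is unchanged when $b$ is multiplied by a norm from $L(\sqrt{-1})$, so we may choose $b$ separately near each point of $\PP^1$. The only possible horizontal ramification is along $\Tr b+2\operatorname{Re}\xi=0$. This curve is the quadratic twist $\Gamma^-$ of $\Gamma$. It is a split component if $\varepsilon=1$ and is unramified if $\varepsilon=0$. There are three local cases at a point $t=0$.
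\begin{itemize}
\item If $\beta$ is unramified above the point, take $b$ to be a unit generating $\OO_\Gamma$. The fiber of $T$ is smooth and unramified, and $\Gamma^-$ is smooth.
\item If $\beta$ ramifies at one point above it, take $b$ to generate $\OO_\Gamma$ and to vanish simply at that point only. The fiber is an unramified pair of conjugate lines, and $\Gamma^-$ is smooth. This lowers $K_T^2$, and hence $\nu$, by one.
\item If $\beta$ ramifies at two points, take $b=tb'$ with $b'$ a unit generating $\OO_\Gamma$, and put $\xi=t\xi'$. The fiber is a smooth split component meeting $\Gamma^-$ transversally at two conjugate points, which we blow up. This lowers $\nu$ by two.
\end{itemize}
This proves \eqref{eq:nu}.

\emph{Case $\Gamma=\PP^1\sqcup\PP^1$.}
The generic fiber is a product of conics with classes $\beta_1,\beta_2$. Up to birational equivalence, these may be replaced by any two of $\beta_1,\beta_2,\beta_1+\beta_2$. Let $r_1,r_2,r_3$ count the ramification points of these three classes. If $X$ is rational, then \eqref{eq:nu} and Proposition~\ref{prop:nu} give $r_i+r_j\le4$ for $i\neq j$. Thus $r_1+r_2+r_3\le6$. Each ramification point is counted twice in this sum, which gives (b).

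Conversely, under (b) we can choose the coordinate and the two classes so that $X$ is given by $|z_1|^2=b_1(t)$ and $|z_2|^2=b_2(t)$, with $\deg b_1=1$ and $\deg b_2\le1$. Eliminating $t$ gives a quadric with a smooth real point.

\emph{Case $\Gamma$ a conic.}
Rationality implies $r\le2$ by \eqref{eq:nu}. Write $\Gamma$ as $y^2=p(t)$. If $r=0$, then $\beta=(-1,-1)$, and $X$ is the quadric $x^2+y^2+z^2=-p(t)$. If $r=2$, we can take $b$ to be a coordinate on $\Gamma\cong\PP^1$. Then $t\mapsto(\Tr b,\Nm b)$ is birational onto a line, and substituting \eqref{eq:weil} into the equation of this line gives a quadric. In both cases $X$ is rational.

\emph{Case $\Gamma$ of genus $g\ge1$.}
Here $j(X_T)\ge1$, so rationality forces $r=0$. Assume $r=0$. The corestriction $(-1,\Nm b)$ is then constant, and it vanishes because $X(\R)\ne\emptyset$. So the generic fiber is a quadric surface. Since $\beta$ is unramified, it extends to a quadric surface bundle $Y\to\PP^1$ with smooth total space.

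If $\beta$ is constant, then $Y$ is $x^2+y^2+z^2=-p(t)$. Since $\beta\ne0$, the form $p$ takes a positive value. Since $Y(\R)$ is connected, $p$ has at most two real roots. So $Y$ is irrational by Corollary~\ref{cor:three}.

If $\beta$ is nonconstant and $g=1$, then $\Gamma(\R)$ has two components, and $\beta$ is nonzero on exactly one. That component does not cover $\PP^1(\R)$, so there are four real branch points $a_i$. Choose the coordinate so that the component lies over the interval containing $\infty$. The pencil $\sum(t-a_i)x_i^2=0$ in $\PP^3$ has the same $(\Gamma,\beta)$, so $Y$ is rational.

If $\beta$ is nonconstant and $g\ge2$, the torsor obstruction applies. To our knowledge this observation is due to Wittenberg; compare \cite{CTP}. The lines in the fibers form a conic bundle $\mathcal F\to\Gamma$ with class $\beta$, and they identify $J(Y)$ with $J(\Gamma)$. If $Y$ were rational, Theorem~\ref{thm:BW} would give an invariant class in $\operatorname{CH}_1(Y_\C)$ of degree one over $\PP^1$. By incidence we would get an invariant divisor class on $\mathcal F_\C$ of degree one on the fibers. This class descends because $\mathcal F(\R)\ne\emptyset$. Then $\beta=0$, a contradiction.
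\end{proof}

\subsection{Plane quartics}

Write $M_t=M(t,\cdot)$ and $M_u=M(\cdot,u)$. The double cover $Y\colon z^2=M$ is smooth. Hence so is the surface $W=\{M=0\}\subset\PP^1\times\PP^2$, and $\det M_t$ has six distinct roots. Put
\[\mathcal R=\{\det M_u\le0\}\subset\PP^2(\R).\]
When $\Delta$ has no real node, $W(\R)$ is the double of $\mathcal R$ along its boundary.

\begin{lem}\label{lem:gram}
Suppose that every real $M_t$ has signature $(1,2)$, that $\Delta$ has no real node, and that $\mathcal R$ is a M\"obius band. Then $c(M_u\perp\qf{1,1,1})$ is the class of a rational conic bundle.
\end{lem}

\begin{proof}
The conic bundle $W\to\PP^1$ has three pairs of conjugate singular fibers. Contract components $E_i,\bar E_i$ of them, for $i=1,2,3$. The result is a Hirzebruch surface whose real locus is a Klein bottle, so it has a section class $L$ with $L^2=1$. Let $F$ be the fiber class, and put $C=L+F-E_1-E_2-E_3$. Then $h^0(C)\ge2$ by Riemann--Roch, and
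\[C+\bar C=-K_W+F=\OO_W(1,1).\]

For independent sections $s_0,s_1$ of $C$, the products $s_i\bar s_j$ extend to a Hermitian matrix of bilinear forms. Its determinant is a constant multiple of $M$. The constant is nonzero, since a rank one Hermitian matrix of bilinear forms is a multiple of a constant matrix. The determinant of Hermitian $2\times2$ matrices is a form of signature $(1,3)$. Comparing with the signature of $M_t$, we get
\[-M=-\phi_0^2+\phi_1^2+\phi_2^2+\phi_3^2\]
with real bilinear forms $\phi_i(t,u)$.

Let $Q=\qf{-1,1,1,1,1}$ and $\phi=(\phi_0,\dots,\phi_3,0)$. The map $\phi(\cdot,u)$ embeds $-M_u$ into $Q$. It is injective for every complex $u$, since a zero of $\phi$ would be a singular point of $W$. For general $u$, the orthogonal complement of its image is Witt equivalent to $M_u\perp\qf{1,1,1}$. So
\[\{(u,x)\in\PP^2\times\PP^4:Q(x)=0,\ x\perp\phi(t,u)\text{ for all }t\}\]
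is an irreducible conic bundle with the required class. For fixed $x$ there are two linear conditions on $u$. Hence this threefold is birational to the quadric $Q=0$.
\end{proof}

\begin{prop}[Theorem~\ref{thm:main}\eqref{it:4}]\label{prop:quartic}
If $\alpha=c(M_u\perp\qf{-1})$, then $X$ is rational if and only if no $M_t$ is negative definite. If $\alpha=c(M_u\perp\qf{1,1,1})$, then $X$ is rational if and only if no $M_t$ has two positive eigenvalues.
\end{prop}

\begin{proof}
In the first case $X$ is birational to the quadric surface bundle $Y$, for which $g=2$. The claim follows from Proposition~\ref{prop:ruled}.

In the second case, suppose first that some $M_t$ is negative definite. Write $M=-t^2|u|^2+2tQ_2+Q_3$. Reducing along the isotropic vector $(1,0,u)$ shows, as in \cite[Section 3]{F2}, that $X$ is birational to
\[Q_2(u)+u\cdot x=Q_3(u)+|x|^2=0\quad\text{in }\PP^5 .\]
The members of this pencil are $M_t(u)+|x+tu|^2$, so the intersection is smooth. By \cite{HT}, it is rational if and only if it contains a real line. By Theorem~\ref{thm:classical}(1) and (2), this holds if and only if almost every $M_t$ has at least two negative eigenvalues. This is the stated condition.

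Now suppose that no $M_t$ is negative definite. It is enough to verify the hypotheses of Lemma~\ref{lem:gram}. By Lemma~\ref{lem:semidef}, there is no real node and no positive definite $M_u$. So $\Delta(\R)$ is the common boundary of $\Omega$ and $\mathcal R$.

At an interior point $u_0$ of $\Omega$ we have $M_t(u_0)<0$ for all $t$. Thus no $M_t$ is definite. Consequently $W(\R)$ is connected, and each real singular fiber is a pair of real lines, of Euler characteristic $-1$. Since $\Omega$ and $\mathcal R$ are connected, $\Delta(\R)$ is a single oval. From $2\chi(\mathcal R)=\chi(W(\R))\le0$ we see that $\mathcal R$ is a M\"obius band and that there is no real singular fiber.

If the constant signature of $M_t$ were $(2,1)$, each real conic would bound a convex disc containing $u_0$. The map $W(\R)\to\PP^2(\R)$ would then be null-homotopic, although it has a section over $\mathcal R$. So the signature is $(1,2)$.
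\end{proof}

\begin{exmp}\label{ex:two}
Let $M=t_0^2Q_1+2t_0t_1Q_2+t_1^2Q_3$, where
\[Q_1=-u^2+uv-w^2,\quad Q_2=3u^2+uv-v^2+w^2,\quad Q_3=-u^2-2uv-2w^2 .\]
Ji and Ji \cite[Section 4.3]{JJ} verify that $\Delta$ is smooth with one oval, that every $M_t$ has signature $(1,2)$, and that $\mathcal R$ is nonorientable. In particular $z^2=M$ is rational. By Lemma~\ref{lem:gram}, adding $(-1,-1)$ to its Brauer class gives a second rational conic bundle with the same discriminant cover.
\end{exmp}

\subsection{Plane quintics}

Over $\C$ the following construction is classical (see \cite{Pr}). Over $\R$ it needs a real base point, which we find by Agrachev's method \cite{Ag}.

\begin{prop}[Theorem~\ref{thm:main}\eqref{it:5}]\label{prop:quintic}
If $\alpha=c(N)$ for a symmetric $5\times5$ matrix $N$ of linear forms, then $X$ is rational.
\end{prop}

\begin{proof}
Suppose that the quadrics $N_u$, for $u\in S^2$, have no common real zero. For small $\epsilon>0$, the set
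\[B=\{(u,x)\in S^2\times\PP^4(\R):N_u(x)\ge\epsilon|x|^2\}\]
is a disc bundle over $\PP^4(\R)$, so $H^4(B)\ne0$. The fiber of $B$ over $u$ retracts onto $\PP^{i-1}(\R)$, where $i$ is the number of eigenvalues of $N_u$ that are at least $\epsilon$. So the Leray spectral sequence has $E_2^{a,b}=H^a(Z_{b+1})$, where $Z_i=\{\lambda_i\ge\epsilon\}$.

We have $Z_5=\emptyset$ by Lemma~\ref{lem:semidef}, and $Z_3\ne S^2$. Hence $H^1(Z_4)\ne0$. By Alexander duality $\{\lambda_4<\epsilon\}$ is disconnected, and therefore so is $A=\{\lambda_4\le0\}$. The sets $A$ and $-A$ cover $S^2$, and their intersection is the preimage of $\Omega$. By the Mayer--Vietoris sequence this preimage has at least three components. So $\Omega$ is disconnected, a contradiction.

Let $e$ be a real base point. The total space of the quadrics is smooth, so $e$ is a smooth point of every $N_u=0$. The pairs consisting of $u$ and a line through $e$ on $N_u=0$ thus form an irreducible conic bundle with class $\alpha$. A given line through $e$ imposes two linear conditions on $u$. So this conic bundle is birational to the $\PP^3$ of lines through $e$.
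\end{proof}

\subsection{Cubic sections of the sphere}

Let $N_v(x)=v^*H(x)v$ be as in Lemma~\ref{lem:normal}(3). The threefold $X_N=\{N=0\}\subset S\times\PP^2$ is smooth. It follows that $H$ vanishes at no complex point and that $\Gamma=\{\det H=0\}$ is a smooth quartic. The second projection makes $X_N$ a conic bundle with split discriminant $\Gamma$. So $J(X_N)$ is the quadratic twist of $J(\Gamma)$.

\begin{prop}[Theorem~\ref{thm:main}\eqref{it:sphere}]\label{prop:sphere}
If $\alpha-c(N)$ is constant, then $X$ is irrational. If $\alpha=c(N\perp\qf{-1,-1})$, then $X$ is rational if and only if no $H(x)$ with $x$ real is negative definite.
\end{prop}

The construction in the rational case uses the following factorization.

\begin{lem}\label{lem:herm}
Suppose that $\alpha=c(N\perp\qf{-1,-1})$ and that no $H(x)$ is negative definite. Then $H=\Phi^*G\Phi$, where $G$ is a constant Hermitian matrix of signature $(2,1)$ and $\Phi$ is a $3\times2$ matrix of complex linear forms. The rank of $\Phi$ is two outside a finite set that is disjoint from its conjugate.
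\end{lem}

\begin{proof}
Along $\Gamma$ the matrix $\adj H$ has rank one, and it is positive semidefinite at real points. By Theorem~\ref{thm:classical}(1), $\adj H|_\Gamma=\kappa\kappa^*$ for a rational section $\kappa$ of $\OO(1)^2$ on $\Gamma_\C$. The divisor of $\kappa$ has the form $D-\bar D$. We may add any real divisor to $D$. We may also add any principal divisor $(e)$, by replacing $\kappa$ with $\kappa e/\bar e$. So we may take $D$ effective and disjoint from $\bar D$.

On $\PP^2_\C$ define
\[\V=\{(\phi,w)\in\OO(1)^2\oplus\OO(2):\phi\kappa=w\text{ on }\Gamma\}.\]
This is the kernel of a map onto a line bundle on $\Gamma$, so it is locally free. There is an exact sequence
\begin{equation}\label{eq:V}
0\to\OO(-1)^2\xrightarrow{\ H\ }\V\to I_D(2)\to0,
\end{equation}
which gives $c_1(\V)=0$ and $c_2(\V)=\deg D-3$. The formula
\[(\phi\,\adj(H)\,\phi'^*-w\bar w')/\det H\]
defines a regular Hermitian pairing between $\V$ and its conjugate. It is perfect because $c_1(\V)=0$, and it restricts to $H$ on $\OO(-1)^2$. At a general real point it is $H\perp\qf{-\det H}$, which has signature $(2,1)$.

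We claim that $\deg D$ can be taken odd. This is clear if $\Gamma(\R)\ne\emptyset$, so assume $\Gamma(\R)=\emptyset$. By polar decomposition, the pairing gives a continuous $\C$-linear involution of $\V$ covering conjugation. Over $\PP^2(\R)$, its eigenbundles are the positive and negative parts $\V^\pm$. Let $a$ be their common first Chern class modulo $2$, and let $\varrho$ generate $H^1(B\Z/2)$. On the fixed locus the equivariant class $c_2(\V)$ is $a\varrho^2$, and the normal bundle has Euler class with leading term $\varrho^2$. Localization modulo $2$ therefore gives
\[c_2(\V)\equiv a[\PP^2(\R)]\pmod2 .\]

If $H$ is positive definite, then $\V^-\cong\OO(2)$ and $a=0$. Otherwise $H$ is everywhere indefinite, and $\V^-=H^-\otimes\OO(-1)$, where $H^-$ is its negative eigenline. In that case $B'=\{(v,x):N_v(x)\ge0\}$ is a disc bundle over $\PP^2(\R)$. By Lemma~\ref{lem:semidef}, the map $B'\to S(\R)=S^2$ has nonempty connected fibers. Its first direct image is the constant sheaf on $\Omega$, generated by the class coming from $H^1(\PP^2(\R))$. As $\Omega$ is connected, the Leray spectral sequence shows that $H^2(S^2)\to H^2(B')$ is injective. So the eigenlines of $H$ have odd Chern class on $\PP^2(\R)$. The same is true of $\OO(-1)$, so again $a=0$. This proves the claim.

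We can now take $\deg D=3$. Its class may be moved by real divisors of degree zero, which are Zariski dense in $J(\Gamma)$. So we can take $D$ effective and not contained in a line.

We can also keep $D$ disjoint from $\bar D$. First, $D-\bar D\not\sim0$. Otherwise the kernel of $H|_\Gamma$ would be spanned by a vector of linear forms, and $H$ would kill this vector on all of $\PP^2$ for degree reasons. Two distinct translates of the theta divisor meet in a curve. So, in the threefold of pairs of effective divisors of degree three with difference $D-\bar D$, the pairs with a common point have dimension at most two.

For this $D$, the sequence \eqref{eq:V} shows that $\V(-1)$ is acyclic. By the pairing and Serre duality, so is $\V(-2)$. Hence $\V\cong\OO^3$ by Beilinson's theorem. The pairing is then a constant matrix $G$, and \eqref{eq:V} provides $\Phi$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sphere}]
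Take $X=X_S$. By Section~\ref{sec:IJ}, in the first case $J(X)$ is the quadratic twist of $J(\Gamma)$, so $X$ is irrational. In the second case $J(X)\cong J(\Gamma)$. We treat its two directions in turn.

\emph{Rationality.}
Suppose that no $H(x)$ is negative definite, and take $\Phi,G$ from Lemma~\ref{lem:herm}. The map $x\mapsto\Phi(x)v$ embeds $N_v$ into the real quadratic space $(\C^3,\operatorname{Re}G)$, of signature $(4,2)$. The orthogonal complement is Witt equivalent to $\qf{1,1}\perp-N_v$, so it defines a conic bundle with class $\alpha$.

After complexification, this conic bundle consists of the tuples $(v,v',y,y')$, up to scaling, with $v,v'\ne0$ and
\[y'Gy=0,\qquad y'G\Phi(x)v+v'\Phi^*(x)Gy=0\quad\text{for all }x .\]
It is irreducible. Indeed, $x\mapsto(\Phi(x)v,v'\Phi^*(x))$ is always injective by the last assertion of the lemma, and $N$ has corank at most two.

For fixed $(y,y')$ there are three linear conditions on $(v,v')\in\C^4$. The map $x\mapsto\Phi(x)v$ is never zero, and it is invertible for all but finitely many $[v]$. So for general $(y,y')$ no nonzero solution has $v'=0$, and likewise none has $v=0$. Hence $X$ maps birationally onto the threefold of $G$-isotropic complex lines. An affine chart of that threefold is the rational quadric $|y_1|^2+|y_2|^2=1$.

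\emph{Irrationality.}
Suppose that $H(x_0)$ is negative definite. Then $N_v(x_0)<0$ for all $v$. By Lemma~\ref{lem:semidef}, every $N_v$ is indefinite. So $\Delta(\R)$ is smooth and separates the signatures $(2,1)$ and $(1,2)$. The connected region $\Omega$ is the complement of $k\ge0$ open discs in $S^2$.

Let $\mathcal R_+,\mathcal R_-\subset\PP^2(\R)$ be the regions where $H$ is positive and negative definite. Let $s_\pm$ count their boundary ovals. Then $\Gamma$ has $s=s_++s_-$ ovals, and $s_-\ge1$. Consider
\[B=\{(v,x)\in S^2\times\PP^2(\R):N_v(x)\le0\}.\]
Its fibers over $S^2$ are contractible over the interior of $\Omega$, and they are homotopy circles over the $k$ closed discs. The point $x_0$ gives a section. Hence $B$ is connected, $b_1(B)=k$ and $\chi(B)=2-k$.

The image of $B$ in $\PP^2(\R)$ is the complement $\mathcal R$ of $\mathcal R_+$. The fibers are spheres over $\overline{\mathcal R}_-$ and are contractible elsewhere. So $\mathcal R$ is connected and $b_1(\mathcal R)=k$.

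If $s_+\ge1$, this gives $k\le s_+$. If $s_+=0$, then $k=1$, and comparing Euler characteristics gives $\chi(\overline{\mathcal R}_-)=0$. Now $\overline{\mathcal R}_-$ lies in the disc $N_v\le0$ for any $v$ interior to $\Omega$, so it is orientable and $s_-\ge2$. In all cases
\[s\ge\max(k+1,2).\]

If $k\ge1$, then $X(\R)\to\Omega$ has circles as fibers over the interior and points over the boundary. Hence $b_1(X(\R))=k-1<s-1$, and $X$ is irrational by Lemma~\ref{lem:betti}.

If $k=0$, then $s_+\ge1$. At a boundary point $x_1$ of $\mathcal R_+$ we have $N_v(x_1)=|l(v)|^2$ for a linear form $l$. Regard $N_v(x)-|w|^2$ as a form on $\OO^3\oplus\mathcal L$, where $\mathcal L_\C=\OO(1,0)\oplus\OO(0,1)$. Then $(x_1,l(v))$ is an isotropic section. It avoids the singular points of the fibers, because the total space is smooth. We may therefore take $X$ to be the conic bundle obtained by reduction along this section.

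Over $S^2$ the reduced bundle has $w_2=w_2(\mathcal L)\ne0$. So $X(\R)$ is a circle bundle over $S^2$ with odd Euler number, and $b_1(X(\R))=0<s-1$. Again $X$ is irrational by Lemma~\ref{lem:betti}.
\end{proof}

\subsection{Cubic sections of the cone}

\begin{prop}[Theorem~\ref{thm:main}\eqref{it:cone}]\label{prop:cone}
In the situation of Lemma~\ref{lem:normal}\textup{(4)}, $X$ is rational if and only if $\mathcal E=\OO(-2)^3$ and $A_1(\cdot,x)$ is not positive definite at any real zero $x$ of $A_0$.
\end{prop}

\begin{proof}
Put $\varphi_0=A_0(x)$ and $\varphi_1=A_1(x)+w_1^2+w_2^2$, so that $\alpha=c(y\varphi_0-\varphi_1)$. This five-dimensional form has the Clifford invariant of a ternary form, and it is everywhere indefinite by Lemma~\ref{lem:semidef}. Scale the ternary form to have the same signed discriminant. The signatures of the two forms, viewed as integers, are congruent modulo $8$ and have absolute value at most $3$. So they agree, and $y\varphi_0-\varphi_1$ is isotropic by Theorem~\ref{thm:classical}(3).

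By Theorem~\ref{thm:classical}(2), the surface $\Sigma=\{\varphi_0=\varphi_1=0\}\subset\PP^4$ has a point $e$ over $\R(t)$. The only singular points of $\Sigma$ are $x=w_1^2+w_2^2=0$, so $e$ is smooth. The generic fiber of $X\dashrightarrow\PP^1_t$ parametrizes lines through $e$ on members of the pencil. Sending such a line to its second intersection with $\Sigma$ is birational.

Hence $X$ is birational to the conic bundle
\[w_1^2+w_2^2=-A_1(t,x)\quad\text{over}\quad T'=\{A_0=0\}\subset\PP(\mathcal E).\]
Its discriminant $\Gamma'=\{A_0=A_1=0\}$ is smooth, because $\{yA_0=A_1\}$ is smooth.

If $\mathcal E=\OO(-1)\oplus\OO(-2)\oplus\OO(-3)$, the first summand is a section of $T'$ with self-intersection $-1$. It has intersection number zero with the $4$-section $\Gamma'$. Contracting it turns $\Gamma'$ into a smooth split plane quartic. So $X$ is irrational by Proposition~\ref{prop:nu}.

If $\mathcal E=\OO(-2)^3$, then $A_0$ is a constant conic with real points. Projection to this conic makes $X$ a quadric surface bundle with eight simple singular fibers. By Proposition~\ref{prop:ruled}, $X$ is rational if and only if every real fiber has a real point. This is the stated condition.
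\end{proof}

\end{document}
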